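# Tame three-point covers with classical Galois groups in cross characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the finite simple quotients of the tame fundamental group of $\mathbb P^1\setminus\{0,1,\infty\}$ in characteristic $p$. We prove that every finite simple classical group which is not of Lie type in characteristic $p$ is such a quotient, with the possible exception of $\mathrm{Sp}_6(2)$ for $p=3$. There is no condition on $p$, the rank, the size of the field or the Sylow $p$-subgroups. The covers come from the residual monodromy of hypergeometric sheaves.

**Contents.** 1. Introduction. 2. Hypergeometric groups I: Basics. 3. Hypergeometric groups II. 4. Tame covers I. 5. Tame covers II. 6. Applications. Appendix A.

## 1. Introduction

In this paper, we construct tamely ramified Galois covers of the projective line in characteristic $p$ which have three branch points and a prescribed simple classical Galois group. We first describe where the problem stands.

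Put $U=\mathbb P^1\setminus\{0,1,\infty\}$ and let $\Pi_p$ be the tame fundamental group of $U$ over $\overline{\mathbb F}_p$. The finite quotients of the full étale fundamental group are known, by the proof of Abhyankar's conjecture due to Raynaud and Harbater. For $\Pi_p$, Grothendieck [SGA1] showed that every finite quotient has two generators, and that every two-generated group of order prime to $p$ occurs. Which groups of order divisible by $p$ occur is a long-standing problem, for which no general answer has even been conjectured (see [HOPS], [BBCL]).

The problem amounts to finding three-point covers in characteristic zero with good reduction at $p$. The main general tool is a criterion of Raynaud [Ra] for groups with a Sylow $p$-subgroup of order $p$. Obus [O] extended it to cyclic Sylow $p$-subgroups and applied it to infinite families of covers. Other results concern special groups. Modular curves give $\mathrm{PSL}_2(\ell)$ for primes $\ell\ne p$, and Bouw and Wewers [BW] treat $\mathrm{SL}_2(p)$. Bell, Booher, Chen and Liu [BBCL] obtain infinitely many symmetric and alternating groups for each $p\ge5$.

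For fixed $p$, a classical group of large rank has non-abelian Sylow $p$-subgroups, so the criterion of Raynaud and Obus does not apply to it. We solve the problem for the simple classical groups in characteristic different from $p$, apart from one group at one prime. By a *simple classical group over $\mathbb F_q$* we mean a simple group in the list
$$\mathrm{PSL}_n(q)\ (n\ge2),\quad \mathrm{PSU}_n(q)\ (n\ge3),\quad \mathrm{PSp}_{2m}(q)\ (m\ge2),$$
$$\Omega_{2m+1}(q)\ (m\ge3,\ q\text{ odd}),\quad \mathrm P\Omega^\pm_{2m}(q)\ (m\ge4).$$

**Theorem 1.1** (Section 5.6). *Let $p$ be a prime and let $G$ be a simple classical group over $\mathbb F_q$ with $p\nmid q$. Assume that $(G,p)$ is none of*
$$(\mathrm{PSL}_2(4),5),\quad(\mathrm{PSL}_3(2),7),\quad(\mathrm{PSU}_4(2),3),\quad(\mathrm{Sp}_6(2),3).$$
*Then $G$ is a quotient of $\Pi_p$.*

**Remark 1.2.** The first three excluded groups are $\mathrm{PSL}_2(5)$, $\mathrm{PSL}_2(7)$ and $\mathrm{PSp}_4(3)$, so they are of Lie type in characteristic $p$. The first is a true exception. Indeed, the elements of $A_5$ of order prime to $5$ have order at most $3$, and a triangle group with all three orders at most $3$ is solvable. We do not decide the case $(\mathrm{Sp}_6(2),3)$. We also do not treat groups in characteristic $p$ or groups of exceptional Lie type.

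The covers are described by two polynomials. Let $\ell\ne p$ be a prime, and let $f,g\in\overline{\mathbb F}_\ell[x]$ be coprime and monic of degree $n\geq 2$ with $f(0)g(0)\ne0$. Let $H(f,g)$ be the finite group generated by their companion matrices.

**Theorem 1.3** (Propositions 4.2 and 4.4).

1. *If all roots of $fg$ have order prime to $p$, then $H(f,g)$ is a quotient of $\Pi_p$.*
2. *Let $p=2$. Suppose that inversion preserves the roots of $f$ and the roots of $g$, that $-1$ is a simple root of $fg$, and that all other roots have odd order. Then $H(f,g)\cap\mathrm{SL}_n$ is a quotient of $\Pi_2$.*

The first part follows quickly from Katz's hypergeometric sheaves [Ka] and Levelt's theorem. It gives no orthogonal group when $p=2$, because a reflection has order $2$. For the second part we start from a wildly ramified sheaf and remove the wild ramification by an Artin–Schreier cover. We then identify the group by lifting to characteristic zero. The rest of the paper finds, for each $(G,p)$, polynomials which avoid $p$ and give exactly the right field, form and spinor norm.

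Several ingredients have a long history. Triples containing a pseudo-reflection were used by Belyi [Be], and later by Reiter [Re], to realize classical groups in characteristic zero. The groups $H(f,g)$ over $\mathbb C$ were classified by Beukers and Heckman [BH]. The method of computing a residual hypergeometric monodromy group from the classification of groups generated by transvections appears, for the Dwork family, in [BGHT, Section 4] for odd $\ell$ and in Yamauchi [Ya, Section 2.3] for $\ell=2$.

The paper is arranged as follows. Section 2 contains the linear algebra of $H(f,g)$, and Section 3 gives criteria for it to be a classical group. Section 4 proves Theorem 1.3. In Section 5 we choose the polynomials and prove Theorem 1.1, leaving five small cases to Appendix A. Section 6 records some consequences.

### 1.1. Notation

Throughout, $\ell\neq p$ are primes, $k=\overline{\mathbb F}_\ell$ and $q=\ell^r$. We write $\mu_N$ for the $N$-th roots of unity in $k$, $\operatorname{ord}z$ for the order of $z\in k^\times$, and $\Phi_N\in k[x]$ for the $N$-th cyclotomic polynomial. Roots are counted with multiplicity. We put $\mathrm{SL}^+=\mathrm{SL}$ and $\mathrm{SL}^-=\mathrm{SU}$. A *reflection* (for odd $\ell$) is an involution which fixes a hyperplane pointwise. If $z^{q^j}=z^{\pm1}$, we put
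$$\{z\}_j=\prod_{i=0}^{j-1}(x-z^{q^i})(x-z^{-q^i})\in\mathbb F_q[x].$$

## 2. Hypergeometric groups I: Basics

### 2.1. Levelt's theorem

**Definition 2.1.** A *pair* $(f,g)$ consists of coprime monic polynomials in $k[x]$ of the same degree $n\ge2$ with $f(0)g(0)\neq0$. Its *level* is the least common multiple of the orders of the roots of $fg$. It is *Kummer* if $f,g\in k[x^d]$ for some $d>1$.

We denote by $A,B$ the companion matrices of $f,g$, acting on $V=k^n$. We put $H=H(f,g)=\langle A,B\rangle$ and $T=A^{-1}B$, and we let $\Delta$ be the normal closure of $T$ in $H$.

The matrix $T-1$ has rank one and $\det T=g(0)/f(0)$. So $T$ is a transvection if $\det T=1$, and a reflection if $\ell$ is odd and $\det T=-1$. The group $H/\Delta$ is generated by the common image of $A$ and $B$.

**Lemma 2.2** (Levelt; cf. [BH, Section 3]). *Let $(f,g)$ be a pair. Any $A',B'\in\mathrm{GL}_n(k)$ with characteristic polynomials $f,g$ and $\operatorname{rank}(A'-B')\le1$ are simultaneously conjugate to $A,B$. The group $H$ is irreducible.*

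*Proof.* The kernel $W$ of $A'-B'$ is a hyperplane. Choose $w\ne0$ with $A'^iw\in W$ for $0\le i\le n-2$. Then $A'^iw=B'^iw$ for $0\le i\le n-1$. If these $n$ vectors were dependent, $W$ would contain a nonzero $A'$-stable subspace, and $f,g$ would have a common root. So they form the required basis.

If $0\ne V'\ne V$ were $H$-stable, then $A-B$ would vanish on $V'$ or on $V/V'$. This again gives a common root. ∎

### 2.2. Twists

For $\tau=(i,\eta)\in\mathbb Z\times\{\pm1\}$ and $z\in k^\times$, put $z^\tau=z^{\eta\ell^i}$. Let $V^\tau$ be the $i$-th Frobenius twist of $V$ if $\eta=1$, and its dual if $\eta=-1$.

We call $\tau$ a *weak symmetry* of $(f,g)$ if, for some $\lambda\in k^\times$, the map $z\mapsto\lambda z^\tau$ preserves the roots of $f$ and the roots of $g$. We call it a *symmetry* if one can take $\lambda=1$. By Lemma 2.2, $\tau$ is a symmetry if and only if $V^\tau\simeq V$ as $H$-modules.

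**Lemma 2.3** (cf. [BH, Section 5]). *Assume $(f,g)$ is not Kummer. Then $\Delta$ is irreducible. If $V^\tau\simeq V$ as $\Delta$-modules, then $\tau$ is a weak symmetry.*

*Proof.* By Clifford's theorem, $V=V_1\oplus\dots\oplus V_d$ with irreducible $\Delta$-modules $V_j$. Since $T-1$ has rank one, $T$ is nontrivial on exactly one of them, which therefore has multiplicity one. Hence the $V_j$ are the isotypic components, and $H/\Delta$ permutes them transitively. Both $A$ and $B$ permute them in a $d$-cycle, so $f,g\in k[x^d]$. Thus $d=1$.

For the second claim, $\mathrm{Hom}_\Delta(V^\tau,V)$ is a line. Hence $V^\tau\otimes\chi\simeq V$ for a character $\chi$ of $H/\Delta$. Take $\lambda=\chi(A)=\chi(B)$. ∎

### 2.3. Invariant forms

**Lemma 2.4.**

1. *If $(r,-1)$ is a symmetry, then $H$ preserves a nondegenerate hermitian form on $\mathbb F_{q^2}^n$.*
2. *If $f,g\in\mathbb F_q[x]$ and $(0,-1)$ is a symmetry, then $H$ preserves a nondegenerate bilinear form $\langle\ ,\ \rangle$ on $\mathbb F_q^n$, unique up to a scalar. It is alternating if $T$ is a transvection, and symmetric if $T$ is a reflection.*
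3. *In case (2) with $\ell=2$, the group $H$ preserves a nonzero quadratic form if and only if $f(1)g(1)=0$. The form can then be taken over $\mathbb F_q$, with polarization $\langle\ ,\ \rangle$.*

*Proof.* The existence and uniqueness of the forms in (1) and (2) follow from $V^\tau\simeq V$ and Schur's lemma. For odd $\ell$, an orthogonal group contains no transvection and a symplectic group contains no reflection. For $\ell=2$, the vectors with $\langle w,w\rangle=0$ form an $H$-stable subspace of codimension at most one. So the form is alternating and $n=2m$ is even.

We prove (3). A quadratic form with zero polarization is the square of a linear form. By irreducibility, a nonzero invariant quadratic form $F$ therefore has nonzero polarization, which we scale to be $\langle\ ,\ \rangle$.

Write $Tw=w+\langle w,v\rangle v$ with $v\in\mathbb F_q^n$. A form $F$ with this polarization is $T$-invariant exactly when $F(v)=1$. Put $v_i=A^iv$. The span of the $v_i$ is $H$-stable, so $v_0,\dots,v_{n-1}$ is a basis. The only candidate for $F$ is thus given by $F(v_i)=1$ for $0\le i<n$. It is $A$-invariant if and only if $F(v_n)=1$.

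Write $f=\sum a_ix^i$ and $g=\sum b_ix^i$. Put $c_0=1$ and $c_h=\langle v_h,v\rangle$ for $h\ge1$. Applying $F$ to $\sum_{i=0}^na_iv_i=0$ gives
$$F(v_n)+1=\sum_{0\le i\le j\le n}a_ia_jc_{j-i}.$$
The determinant formula for a rank one perturbation gives
$$g(x)=f(x)\bigl(1+\langle(x-A)^{-1}Av,v\rangle\bigr)=f(x)\sum_{h\ge0}c_hx^{-h}.$$
So $F(v_n)+1$ is the constant term $\sum a_ib_i$ of $f(x^{-1})g(x)$. As $f$ and $g$ are palindromic, this equals $a_mb_m=f(1)g(1)$. ∎

**Remark 2.5.** For $\ell=2$, the choice $f=(x-1)^n$ therefore never gives the full symplectic group. This differs from the statement for $n=4$ in [Ya, Proposition 2.12]. The two linear conditions on the quadratic form obtained there do have a nonzero solution.

**Lemma 2.6.** *Let $F$ be a nondegenerate quadratic form on $\mathbb F_q^{2m}$. Let $B\in\mathrm O(F)$ have characteristic polynomial $g=\prod_a\{z_a\}_{j_a}$, where $z_a\in C_a\setminus\{\pm1\}$, $C_a=\mu_{q^{j_a}-\varepsilon_a}$ and $\varepsilon_a=\pm1$.*

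1. *The type of $F$ is $\prod_a\varepsilon_a$.*
2. *For odd $q$, we have $B\in\Omega(F)$ if and only if the number of $a$ such that $z_a$ is not a square in $C_a$ is even.*

*Proof.* (1) Decompose the space under the semisimple part of $B$. Two distinct, mutually reciprocal irreducible factors of $g$ contribute a hyperbolic subspace. A self-reciprocal irreducible factor of multiplicity $e$ contributes an orthogonal sum of $e$ nondegenerate irreducible subspaces, each of minus type [Hu]. So the type is $(-1)^\nu$, where $\nu$ counts the self-reciprocal irreducible factors with multiplicity.

Fix $a$ and drop it from the notation. Let $d\geq 1$ be minimal with $z^{q^d}=z^\delta$ for some $\delta=\pm1$. Then $\{z\}_j=\{z\}_d^{j/d}$ and $\delta^{j/d}=\varepsilon$. The polynomial $\{z\}_d$ is irreducible if $\delta=-1$, and has no self-reciprocal irreducible factor if $\delta=1$. Thus $\{z\}_j$ contributes $\varepsilon$ to $(-1)^\nu$.

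(2) We have $\det B=1$, and $-1$ is not an eigenvalue of $B$. By Zassenhaus's formula [Za], the spinor norm of $B$ is the class of $\det((1+B)/2)$, hence of $g(-1)$. If $u^2=z$, then $\{z\}_j(-1)$ is the norm of $(u+u^{-1})^2$ from $\mathbb F_{q^j}$ to $\mathbb F_q$. This norm is a square exactly when $u+u^{-1}\in\mathbb F_{q^j}$. Since $u^{q^j}=\pm u^\varepsilon$, that happens exactly when $u\in C$. ∎

## 3. Hypergeometric groups II

### 3.1. Groups generated by pseudo-reflections

We use two classification theorems. The first is due to Kantor [Kan], building on work of Wagner, Piper and Pollatsek. We follow the statement in [E, Theorem 1.4].

**Theorem 3.1.** *Let $\Delta\subset\mathrm{SL}_n(s)$ be absolutely irreducible, generated by transvections, and with trace field $\mathbb F_s$. Then $\Delta$ is conjugate to one of the following groups:*

1. *$\mathrm{SL}_n(s)$, $\mathrm{SU}_n(\sqrt s)$, $\mathrm{Sp}_n(s)$, or $\mathrm O^\pm_n(s)$ with $s$ even;*
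2. *$D\rtimes S_n$ with $s$ even, where $D\simeq\mu_a^{n-1}$ is the group of diagonal matrices of determinant one with entries in $\mu_a$, and $a>1$ is odd;*
3. *$S_M$ with $s=2$, $n$ even and $M\in\{n+1,n+2\}$, acting on the nontrivial composition factor of its permutation module;*
4. *$\mathrm{SL}_2(5)\subset\mathrm{SL}_2(9)$, $3\cdot A_6\subset\mathrm{SL}_3(4)$, or $3\cdot\mathrm{PSU}_4(3).2\subset\mathrm{SU}_6(2)$.*

In case (3) with $M\ge7$, the transvections are the transpositions.

The second is the orthogonal case of the theorem of Wagner [Wa] and Zalesskii and Serezhkin [ZS]; see also [KM, Section 1]. The other groups in their list have degree at most $6$ or preserve no symmetric form.

**Theorem 3.2.** *Let $q$ be odd and $n\ge7$, and let $F$ be a nondegenerate quadratic form on $\mathbb F_q^n$. Let $\Delta\subset\mathrm O(F)$ be absolutely irreducible, generated by reflections, and with trace field $\mathbb F_q$. Then one of the following holds:*

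1. *$\Delta\supset\Omega(F)$;*
2. *over $k$, $\Delta$ is a Weyl group of type $A_n$, $B_n$, $D_n$, $E_7$ or $E_8$, acting on the reduction of its reflection representation;*
3. *$\ell\mid n+2$, and $\Delta$ is the Weyl group of type $A_{n+1}$, acting on the $n$-dimensional composition factor of that reduction.*

### 3.2. Monodromy groups

Define subgroups of $\mathbb Z\times\{\pm1\}$ by
$$\Sigma_\varepsilon=\langle(r,\varepsilon)\rangle\quad(\varepsilon=\pm1),\qquad\Sigma_0=r\mathbb Z\times\{\pm1\}.$$

**Definition 3.3.** A pair is *of type* $\Sigma$ if it is not Kummer, every element of $\Sigma$ is a symmetry, and every weak symmetry lies in $\Sigma$.

For such a pair, Lemma 2.3 shows that $\Delta$ is irreducible and that
$$V^\tau\simeq V\text{ as $\Delta$-modules}\iff\tau\in\Sigma.\tag{3.1}$$
In particular, the trace field of $\Delta$ is $\mathbb F_q$ for $\Sigma_{+1}$ and $\Sigma_0$, and $\mathbb F_{q^2}$ for $\Sigma_{-1}$.

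We also use the following fact. Suppose two permutations of $M$ letters differ by a transposition and generate a transitive group. Then one is an $M$-cycle and the other has two cycles. Indeed, one of them has both transposed letters in the same cycle, and its cycles are then stable under the whole group.

**Proposition 3.4.** *Put $Q=\varepsilon q$. Let $(f,g)$ be of type $\Sigma_\varepsilon$ with $n\ge3$, $(Q,n)\ne(-2,3)$ and $\det A=\det B=1$. Assume the following.*

(a) *If $\ell=2$, then $\{f,g\}$ is not of the form $\{x^n-1,\ (x^b-c)(x^{n-b}-c^{-1})\}$ with $0<b<n$.*

(b) *If $(Q,n)=(4,3)$, then $7$ divides $|H|$.*

(c) *If $(Q,n)=(-2,6)$, then the image of $H$ in $\mathrm{PGL}_6(k)$ has an element of order $11$ or $15$.*

*Then $H=\mathrm{SL}^\varepsilon_n(q)$.*

*Proof.* We have $\Delta\subset H\subset\mathrm{SL}_n^\varepsilon(q)$, and we go through Theorem 3.1. By (3.1), $\Delta$ is not self-dual, and it is not unitary if $\varepsilon=1$. So case (3) is impossible, and case (1) gives $\Delta=\mathrm{SL}_n^\varepsilon(q)$.

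In case (4), (3.1) forces $(Q,n)=(4,3)$ or $(-2,6)$. The projective image of $H$ then embeds in $\operatorname{Aut}(A_6)$ or $\operatorname{Aut}(\mathrm{PSU}_4(3))$, respectively. The first has order prime to $7$, and the second has no element of order $11$ or $15$ [At]. This contradicts (b) or (c).

Consider case (2). If $(n,a)=(3,3)$, then $\Delta$ is unitary with trace field $\mathbb F_4$, and we have excluded this. Otherwise $D$ is characteristic in $\Delta$. For $n\ge4$ it is the largest normal subgroup of odd order. For $n=3$ it is the only abelian subgroup of order $a^2$, since an abelian subgroup of odd order not contained in $D$ meets $D$ in scalars and so has order at most $9$.

The coordinate axes are the eigenspaces of $D$, so $H$ permutes them transitively. The element $T$ induces a transposition. By the fact above, $\{f,g\}$ has the form excluded in (a). ∎

**Proposition 3.5.** *Let $(f,g)$ be of type $\Sigma_0$, with $T$ a transvection.*

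1. *Let $\ell$ be odd. If $(n,q)=(2,9)$, assume $H$ has an element of order $8$. Then $H=\mathrm{Sp}_n(q)$.*
2. *Let $\ell=2$. If $q=2$, assume that $n\ge6$ and that $\{f,g\}$ is not of the form*
$$\left\{\frac{x^M-1}{(x-1)^{M-n}},\ \frac{(x^b-1)(x^{M-b}-1)}{(x-1)^{M-n}}\right\},\qquad M\in\{n+1,n+2\},\ 0<b<M.\tag{3.2}$$
*Then $H=\mathrm{Sp}_n(q)$ if $f(1)g(1)\ne0$. Otherwise $H$ is the full orthogonal group of the form in Lemma 2.4(3).*

Note that (3.2) is impossible if $fg$ has a root of order greater than $n+2$.

*Proof.* We have $\Delta\subset H\subset\mathrm{Sp}_n(q)$. For odd $\ell$, Theorem 3.1 and (3.1) leave only $\Delta=\mathrm{Sp}_n(q)$ and $\Delta=\mathrm{SL}_2(5)$. The latter is its own normalizer in $\mathrm{SL}_2(9)$ and has no element of order $8$.

Let $\ell=2$. The groups in case (2) with $n\ge3$, and those in case (4), are not self-dual. In case (3) we have $M\ge7$, so all automorphisms of $\Delta$ are inner. As $\mathrm{Sp}_n(2)$ has no nontrivial scalars, $H=\Delta=S_M$. Then $T$ is a transposition, and the fact above gives (3.2), which is excluded.

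Hence $\Delta$ is $\mathrm{Sp}_n(q)$, or $\mathrm O_n^\pm(q)$, or $n=2$ and $\Delta$ is dihedral. In the last two cases $\Delta$ preserves a quadratic form with polarization $\langle\ ,\ \rangle$. By irreducibility this form is unique, so it is $H$-invariant. Lemma 2.4(3) now shows that $\Delta=\mathrm{Sp}_n(q)$ exactly when $f(1)g(1)\neq0$, and that $\Delta$ is the full orthogonal group otherwise, provided $n\ge4$. (We assert and use the orthogonal conclusion only for $n\ge4$.) ∎

**Proposition 3.6.** *Let $\ell$ be odd and $n\ge7$. Let $(f,g)$ be of type $\Sigma_0$, with $T$ a reflection and with invariant quadratic form $F$. Assume that, for some $N$, one of $f,g$ vanishes at some but not all elements of order $N$ in $k^\times$. Then $H\supset\Omega(F)$.*

*Proof.* Otherwise $\Delta$ is one of the Weyl groups in Theorem 3.2.

In types $B$ and $D$, the diagonal subgroup is the largest normal $2$-subgroup, and its eigenspaces are the coordinate axes. So the orthogonal group $H$ consists of signed permutation matrices.

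In types $A$ and $E$, conjugation by $h\in H$ sends the simple reflections to reflections whose pairwise products have the same orders. The diagram is a simply laced tree, so the new roots can be signed to have the original Gram matrix. The automorphism is therefore induced by an automorphism of the root system. Such an automorphism is $\pm$ an element of the Weyl group. By Schur's lemma, $h\in\pm\Delta$.

In all cases $f$ and $g$ are reductions of products of cyclotomic polynomials. This contradicts the assumption. ∎

## 4. Tame covers I

### 4.1. Hypergeometric sheaves

For a character $\chi$ of finite order of the tame fundamental group of $\mathbb G_m$ over $\overline{\mathbb F}_p$, let $\mathcal L_\chi$ be the corresponding $\overline{\mathbb Q}_\ell$-sheaf.

**Theorem 4.1** (Katz [Ka, Theorem 8.4.2]). *Let $n'\in\{n,n-1\}$. Let $\chi_1,\dots,\chi_n$ and $\rho_1,\dots,\rho_{n'}$ be such characters, with $\chi_i\ne\rho_j$ for all $i,j$. There is a $\overline{\mathbb Q}_\ell$-sheaf of generic rank $n$ on $\mathbb G_m$ whose monodromy at $0$ is tame with semisimplification $\bigoplus\mathcal L_{\chi_i}$, and which has the following properties.*

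1. *If $n'=n$, it is lisse on $U$ and tame. Its monodromy at $1$ is a pseudo-reflection, and its monodromy at $\infty$ has semisimplification $\bigoplus\mathcal L_{\rho_j}$.*
2. *If $n'=n-1$, it is lisse on $\mathbb G_m$. Its monodromy at $\infty$ is the direct sum of a tame representation with semisimplification $\bigoplus\mathcal L_{\rho_j}$ and a character of Swan conductor one.*

**Proposition 4.2.** *If the level of $(f,g)$ is prime to $p$, then $H$ is a quotient of $\Pi_p$. The inertia groups above $0,1,\infty$ are generated by conjugates of $A,T,B$.*

*Proof.* By [SGA1, XIII, 2.12], $\Pi_p$ is topologically generated by generators $\gamma_0,\gamma_1,\gamma_\infty$ of inertia groups with $\gamma_0\gamma_1\gamma_\infty=1$. Choose the $\chi_i$ and $\rho_j$ so that their values at $\gamma_0$ are the Teichmüller lifts of the roots of $f$ and $g$. This is possible because the level is prime to $p$. These characters take the same values at $\gamma_\infty^{-1}$.

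Reduce a stable lattice in the sheaf of Theorem 4.1(1). The images of $\gamma_0$ and $\gamma_\infty^{-1}=\gamma_0\gamma_1$ have characteristic polynomials $f$ and $g$, and their difference has rank at most one. Now apply Lemma 2.2. ∎

**Lemma 4.3.** *In Proposition 4.2, suppose that $T$ has order $2$ and that $H_0\subset H$ is a subgroup of index $2$ with $T\notin H_0$. Then $H_0$ is a quotient of $\Pi_p$.*

*Proof.* Let $Y\to\mathbb P^1$ be the $H$-cover. Exactly one of $A,B$ lies outside $H_0$. So the tame double cover $Y/H_0\to\mathbb P^1$ is branched at $1$ and at one of $0,\infty$, and $Y/H_0\simeq\mathbb P^1$. The tame cover $Y\to Y/H_0$ is unramified above $1$. Only three points of $Y/H_0$ lie above $\{0,\infty\}$. ∎

### 4.2. The case $p=2$

**Proposition 4.4.** *Let $\ell$ be odd, and let $(f,g)$ be a pair with symmetry $(0,-1)$. Suppose that $-1$ is a simple root of $fg$ and that all other roots have odd order. Then $H\cap\mathrm{SL}_n(k)$ is a quotient of $\Pi_2$.*

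*Proof.* After interchanging $f$ and $g$ if necessary, write $g=(x+1)g_1$. The product of the roots of $f$ is $1$, and so is the product of the roots of $g_1$.

Let $\kappa=\overline{\mathbb F}_2$, let $R=W(\kappa)$, and let $\overline K$ be an algebraic closure of its fraction field. Choose standard generators $\gamma_0,\gamma_{1/4},\gamma_\infty$ of $\pi_1(\mathbb P^1_{\overline K}\setminus\{0,\frac14,\infty\})$ with product one. Then $\gamma_0$ specializes to a generator of the tame fundamental group of $\mathbb G_{m,\kappa}$. We use it to attach characters $\chi_i$ and $\rho_j$ to the roots of $f$ and $g_1$, as before.

*Step 1: a tame sheaf on $U_\kappa$.* Let $\mathcal F$ be the reduction of a stable lattice in the sheaf of Theorem 4.1(2). After rescaling the coordinate $t$ of $\mathbb G_m$, the character of Swan conductor one is a tame twist of the sign sheaf $\mathcal L_\psi$ of the cover $u^2+u=t$. Since $\ell$ is odd, near $\infty$ we have
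$$\mathcal F\simeq\mathcal T\oplus(\mathcal L\otimes\mathcal L_\psi),$$
with $\mathcal T$ and $\mathcal L$ tame of ranks $n-1$ and $1$.

Define $\varphi:U_R\to\mathbb G_{m,R}$ by $t=u(1-u)$, and put $\iota(u)=1-u$. The special fibre of $\varphi$ is the above Artin–Schreier cover. Thus $\mathcal G=\varphi^*\mathcal F$ is a tame, $\iota$-equivariant local system on $U_\kappa$. We show that its monodromy group is $H\cap\mathrm{SL}_n(k)$.

*Step 2: lifting.* Restriction to the special fibre gives two equivalences ([SGA1, XIII, Sections 2 and 5], [LO, Appendix A]):

- from finite étale covers of $U_R$ to tame covers of $U_\kappa$;
- from finite étale covers of $\operatorname{Spec}R[[z]][1/z]$ to tame covers of $\operatorname{Spec}\kappa((z))$.

By the first, $\mathcal G$ extends to an $\iota$-equivariant local system $\mathcal G_R$ on $U_R$. The specialization map is surjective, so $\mathcal G_{\overline K}$ and $\mathcal G$ have the same monodromy group.

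Put $z=1/u$ and $\mathcal D=\operatorname{Spec}R[[z]][1/z]$. We have $\iota(z)=z/(z-1)$ and $1/t=z^2/(z-1)$. So $\iota$ acts on $\mathcal D$, and $\varphi$ maps $\mathcal D$ to $\operatorname{Spec}R[[1/t]][t]$. By the second equivalence, $\mathcal T$ and $\mathcal L$ extend to the latter scheme, and there is an $\iota$-equivariant isomorphism
$$\mathcal G_R|_{\mathcal D}\simeq\varphi^*\mathcal T_R\oplus(\varphi^*\mathcal L_R\otimes\mathrm{sgn}).\tag{4.1}$$
Here $\mathrm{sgn}$ is the constant sheaf on which $\iota$ acts by $-1$.

*Step 3: the local monodromy in characteristic zero.* The fixed point $u=1/2$ of $\iota$ comes from the point $z=2$ of $\mathcal D$. At that point, $\iota$ acts trivially on the stalk of any sheaf pulled back by $\varphi$. By (4.1), it acts on the stalk of $\mathcal G_R$ as a reflection. Therefore $\mathcal G_{\overline K}$ descends along $\varphi$ to a local system $\mathcal F'$ on $\mathbb P^1_{\overline K}\setminus\{0,\frac14,\infty\}$, on which $\gamma_{1/4}$ acts as a reflection.

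The map $\varphi$ is étale along $u=0$, so $\gamma_0$ has characteristic polynomial $f$ on $\mathcal F'$. Pulling (4.1) back to $\overline K((z))$ shows that $\gamma_\infty^{-1}$ has characteristic polynomial $(x-c)g_1$ for some $c$. Taking determinants in $\gamma_\infty^{-1}=\gamma_0\gamma_{1/4}$ gives $c=-1$.

By Lemma 2.2, $\mathcal F'$ has monodromy group $H$. The determinant takes the values $1,-1,-1$ on the three generators, and so does the character of the double cover $\varphi$. Hence $\mathcal G_{\overline K}$ has monodromy group $H\cap\mathrm{SL}_n(k)$. ∎

## 5. Tame covers II

In this section we choose a pair for each classical group and each $p$.

### 5.1. Generic roots

We call $z\in k^\times$ *$j$-generic* if $N=\operatorname{ord}z>2$ and $rj$ is the least $a>0$ with $\ell^a\equiv\pm1\pmod N$. A sufficient condition is
$$q^j\equiv\pm1\pmod N\quad\text{and}\quad N>q^{j/2}+1,\tag{5.1}$$
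because the least such $a$ divides $rj$. For $Q=\varepsilon q$ and $z^{Q^j}=z$, put
$$[z]_j=\prod_{i=0}^{j-1}(x-z^{Q^i}).$$

**Lemma 5.1.** *Let $z$ be $j$-generic. Then $\{z\}_j$ is squarefree, and $z^\tau$ is a root of it only if $\tau\in\Sigma_0$. If $z^{Q^j}=z$, then $[z]_j$ is squarefree, and $z^\tau$ is a root of it only if $\tau\in\Sigma_\varepsilon$.*

*Proof.* A congruence $\eta\ell^i\equiv\pm q^h\pmod N$ forces $i=r(h+je)$ with $e\in\mathbb Z$. This gives all claims but the last. If $\eta\ell^i\equiv Q^h$ and $Q^j\equiv1$, it also gives $\eta=\varepsilon^{h+je}$, since $N>2$. ∎

A factor $[z]_j$ (for $\Sigma_\varepsilon$) or $\{z\}_j$ (for $\Sigma_0$) of a polynomial is called *generic* if $z$ is $j$-generic and the remaining roots of the polynomial have order different from $\operatorname{ord}z$.

**Lemma 5.2.** *Let $\Sigma$ be $\Sigma_\varepsilon$ or $\Sigma_0$. Suppose that every element of $\Sigma$ is a symmetry of $(f,g)$, and that $f$ or $g$ has a generic factor. Then $(f,g)$ is of type $\Sigma$ in each of the following cases:*

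(i) *$1$ is the only multiple root of $f$;*

(ii) *$\Sigma=\Sigma_\varepsilon$, the only root of $f$ fixed by $z\mapsto z^Q$ is $1$, and the other roots of $f$ have order greater than $n$;*

(iii) *$\Sigma=\Sigma_0$, $\ell=2$, and all roots of $g$ have the same prime order.*

*Proof.* We first claim that multiplication by an element $\zeta$ of prime order cannot preserve the roots of both $f$ and $g$. This is clear in (i). In (ii), $\zeta$ would be a root of $f$ of order dividing $n$. In (iii), the coset $z\langle\zeta\rangle$ of a root $z$ of $g$ contains $1$ or an element of composite order.

So if $f,g\in k[x^d]$, then $d$ is a power of $\ell$. The generic factor provides a simple root, so $d=1$.

Now let $\theta(z)=\lambda z^\tau$ preserve the roots of $f$ and of $g$. In (i), $\theta(1)=1$, so $\lambda=1$. In (ii), the commutator of $z\mapsto z^Q$ and $\theta$ is multiplication by $\lambda^{Q-1}$, which is trivial by the claim. Hence $\theta$ commutes with $z\mapsto z^Q$, so it fixes $1$ and $\lambda=1$. In (iii), the commutator of $\theta$ and inversion is multiplication by $\lambda^2$, so again $\lambda=1$.

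Thus $\theta$ preserves orders, and hence the roots of the generic factor. Lemma 5.1 gives $\tau\in\Sigma$. ∎

### 5.2. Linear and unitary groups

**Proposition 5.3.** *Let $Q=\varepsilon q$ and $n\ge3$. Assume that $n\ge5$ if $Q=-2$, and that $(Q,n,p)\ne(2,3,7)$. Then $\mathrm{SL}_n^\varepsilon(q)=H(f,g)$ for a pair of level prime to $p$.*

*Proof.* Put $M_j=|(Q^j-1)/(Q-1)|$. If $z^{M_j}=1$, the product of the roots of $[z]_j$ is $1$. We use four facts.

- $M_n$ and $M_{n-1}$ are coprime, and $M_n\equiv\pm n\pmod{Q-1}$.
- For $j\ge3$ we have $M_j>q^{j/2}+1$, unless $Q=-2$ and $j\le4$. This is clear for $Q>0$. For $Q<0$ it follows from $M_3=q^2-q+1$, $M_4=(q-1)(q^2+1)$ and $M_j\ge(q^j-1)/(q+1)$.
- If $n\ge4$ and $(Q,n)\ne(-2,5)$, then $M_{n-1}>n$. This follows from the previous fact when $q\ge3$ or $n\ge6$, and is clear for $Q=2$.
- If $(Q,n)\ne(2,6)$, Zsigmondy's theorem [Zs] gives a prime $\pi$ modulo which $Q$ has order $n$. Then $\pi\mid M_n$, $\pi\nmid Q^2-1$ and $\pi>n$.

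Consider the following pairs.

| | condition | $f$ | $g$ | orders |
|---|---|---|---|---|
| (L1) | $p\nmid M_n$ | $(x-1)^n$ | $[z]_n$ | $\operatorname{ord}z=M_n$ |
| (L2) | $Q\ne2$, $p\nmid Q^{n-1}-1$ | $(x-1)^n$ | $[y]_{n-1}(x-c)$ | $\operatorname{ord}y=\lvert Q^{n-1}-1\rvert$ |
| (L3) | $p$ divides $n$ and $Q-1$ | $(x-1)[w]_{n-1}$ | $[z]_n$ | $\operatorname{ord}w=M_{n-1}$, $\operatorname{ord}z=M_n'$ |
| (L4) | $Q=2$, $p$ divides $M_n$, $n\ge4$ | $(x-1)[w]_{n-1}$ | see below | $\operatorname{ord}w=M_{n-1}$ |

In (L2), $c^{-1}$ is the product of the roots of $[y]_{n-1}$. It has order $|Q-1|$, which lies strictly between $1$ and $\operatorname{ord}y$. In (L3), $M_n'$ is the prime-to-$p$ part of $M_n$. It is divisible by $\pi$, so $z\neq1$.

In (L4), take irreducible polynomials over $\mathbb F_2$ of degrees $2,3,4,5$ with roots of orders $3,7,5,31$, and discard the one with roots of order $p$, if any. Every $n\ge4$ is a sum of the remaining degrees, with repetitions allowed. Let $g$ be a corresponding product. It has no irreducible factor of degree $1$ or $n-1$, so it is prime to $f$.

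Each row gives a pair of level prime to $p$, with $\det A=\det B=1$ and with symmetry $(r,\varepsilon)$. At least one row applies, because a prime dividing $M_n$ and $Q^{n-1}-1$ divides $Q-1$ and $n$.

*The pairs are of type $\Sigma_\varepsilon$.* In (L1) and (L2), the factors $[z]_n$ and $[y]_{n-1}$ are generic by (5.1), and Lemma 5.2(i) applies. In (L4), and in (L3) with $n\ge4$, the factor $[w]_{n-1}$ is generic and Lemma 5.2(ii) applies. Note that $Q=-2$ forces $n\ge6$ in (L3).

There remains (L3) with $n=p=3$. Here $\operatorname{ord}w=|Q+1|\ge4$, so the condition on $f$ in Lemma 5.2(ii) holds.

If $\varepsilon=-1$, then $q>2$, and a prime modulo which $\ell$ has order $6r$ divides $M_3'$. So $z$ is $3$-generic and the lemma applies.

If $\varepsilon=1$, the proof of the lemma still shows that the pair is not Kummer and that every weak symmetry $(i,\eta)$ is a symmetry. As $[w]_2=\{w\}_1$ and $w$ is $1$-generic, we get $r\mid i$. Since $q$ has order $3$ modulo $\pi$, the element $z^{-1}$ is not a root of $g$. Hence $\eta=1$.

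*Condition (a) of Proposition 3.4.* We always have $g(1)\ne0$. So the condition can fail only if $f=x^n-1$ and $g$ is a product of two binomials. The first equality puts us in (L1) or (L2), with $n$ a power of $2$. The second property implies that, among any three roots of $g$, two have a quotient of order less than $n$. But in (L1) the quotients of $z,z^Q,z^{Q^2}$ have orders divisible by $\pi>n$. In (L2) the quotients of $y,y^Q,c$ have orders divisible by $M_{n-1}>n$.

*Conditions (b) and (c).* For $(Q,n)=(4,3)$, use (L1) if $p\nmid21$ and (L3) if $p=3$. In both cases $7\mid\operatorname{ord}z$. For $(Q,n)=(-2,6)$, use (L2) if $p\nmid33$ and (L3) if $p=3$. Then $\operatorname{ord}y=33$ or $\operatorname{ord}w=11$. The cases $(Q,n,p)=(4,3,7)$ and $(-2,6,11)$ are in Appendix A. Proposition 3.4 completes the proof. ∎

### 5.3. Symplectic groups

**Proposition 5.4.** *Let $n=2m\ge2$, and suppose $\mathrm{PSp}_n(q)$ is simple. If $(n,q,p)\ne(2,4,5),(6,2,3)$, then $\mathrm{Sp}_n(q)=H(f,g)$ for a pair of level prime to $p$.*

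*Proof. Case 1: $\ell$ and $p$ are odd.* Choose $\delta=\pm1$ with $p\nmid q-\delta$, taking $\delta=-1$ if $q=3$ and $\delta=1$ if $q=9$. Let $z$ have order $q-\delta$. It is $1$-generic by (5.1). Put
$$f=(x-1)^n,\qquad g=\{z\}_1(x+1)^{n-2}.$$
Lemma 5.2(i) and Proposition 3.5(1) apply. For $(n,q)=(2,9)$, the matrix $B$ has order $8$.

*Case 2: $\ell$ is odd and $p=2$.* Choose $\delta$ so that $N=(q^m-\delta)/2$ is odd, and let $z$ have order $N$. It is $m$-generic by (5.1) if $q^m\ge9$. If $q^m\in\{5,7\}$, it is $m$-generic because $N=3$ and $rm=1$. Put $f=(x-1)^n$ and $g=\{z\}_m$, and argue as before.

For $(n,q)=(2,9)$ we have $N=5$, so $s=\operatorname{tr}B$ satisfies $s^2+s=1$. The trace of $AT^{-1}=2A-B$ is $1-s$, whose square is $2$. So this element has order $8$.

*Case 3: $\ell=2$.* Put $N=q^m+1$ if $p\nmid q^m+1$, and $N=q^m-1$ otherwise. Under our assumptions, $N>n+2$ and $N>q^{m/2}+1$. Let $z$ have order $N$ and put $f=\{z\}_m$.

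Choose $z'\in\mu_N$ of prime order with $f(z')\ne0$. If $N$ is composite, any element of prime order will do. If $N$ is prime, one exists because $N-1>n$. Put $g=\{z'\}_m$. Then $f(1)g(1)\ne0$, and Lemma 5.2(iii) and Proposition 3.5(2) apply. ∎

### 5.4. Orthogonal groups in even characteristic

**Proposition 5.5.** *Let $\ell=2$, $n=2m\ge8$ and $\varepsilon=\pm1$. Then $\mathrm O_n^\varepsilon(q)=H(f,g)$ for a pair of level prime to $p$.*

*Proof.* The group $\mathrm O_8^+(2)$ with $p\in\{3,5\}$ is treated in Appendix A, and we exclude it here. Put $f=(x-1)^n$. If $p\nmid q^m-\varepsilon$, put $g=\{z\}_m$ with $\operatorname{ord}z=q^m-\varepsilon$.

Suppose $p\mid q^m-\varepsilon$. Choose $j$ and $\delta=\pm1$ so that $q^j-\delta$ is greater than $1$ and prime to $p$. We take $j=1$, except that $(j,\delta)=(2,-1)$ when $(q,p)=(2,3)$. Then $p\nmid q^{m-j}-\varepsilon\delta$ and $m-j\ge3$. Put
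$$g=\{z\}_{m-j}\{z'\}_j,\qquad\operatorname{ord}z=q^{m-j}-\varepsilon\delta,\quad\operatorname{ord}z'=q^j-\delta.$$

In both cases the factor containing $z$ is generic. So the pair is of type $\Sigma_0$ by Lemma 5.2(i). Since $f(1)=0$, there is an invariant quadratic form, and it has type $\varepsilon$ by Lemma 2.6.

By Proposition 3.5(2), it remains to rule out (3.2) for $q=2$. We have $\operatorname{ord}z>n+2$ except when $(m,j)=(4,1)$ or $(5,2)$. In these cases $\varepsilon=-1$, and $g$ is $\Phi_7\Phi_3$ or $\Phi_7\Phi_5$, respectively. The first polynomial in (3.2) is $\Phi_3\Phi_9$ or $\Phi_5^2$ for $n=8$, and $\Phi_{11}$ or $(x+1)^2\Phi_3^4$ for $n=10$. None of these equals $f$ or $g$. ∎

### 5.5. Orthogonal groups in odd characteristic

**Proposition 5.6.** *Let $q$ be odd, and let $\Omega$ be $\Omega_{2m+1}(q)$ with $m\ge3$, or $\Omega_{2m}^\varepsilon(q)$ with $m\ge4$. There is a pair such that $T$ is a reflection and $H=\Omega\langle T\rangle$. For odd $p$ its level can be taken prime to $p$. For $p=2$ it can be taken to satisfy the hypotheses of Proposition 4.4.*

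*Proof.* Euler's function satisfies
$$\phi(q^j\pm1)>2j\quad(j\ge3),\qquad\phi\bigl((q^j\pm1)/2\bigr)>2j\quad(j\ge4).\tag{5.2}$$
This follows from $\phi(N)\ge\sqrt N$ for $N>6$, apart from the values $N=26,28,40,41$, which one checks directly. The second inequality also holds for $j=3$ when $(q^j\pm1)/2$ is odd.

Each $g$ below has a factor $\{z\}_h$ with $h\ge3$, which is generic by (5.1), and $\phi(\operatorname{ord}z)>2h$ by (5.2). Also $g(0)=-f(0)$, and $1$ is the only multiple root of $f$. So Lemma 5.2(i) and Proposition 3.6 give $H\supset\Omega(F)$. It then suffices to check the type of $F$, and that $A$ or $B$ lies in $\Omega(F)$.

*The case $n=2m+1$.* Put $f=(x-1)^n$ and $g=(x+1)\{z\}_m$. For odd $p$, let $\operatorname{ord}z$ be one of $q^m\pm1$ which is prime to $p$. For $p=2$, let it be the odd one of $(q^m\pm1)/2$. The matrix $A$ has odd order, so it lies in $\Omega(F)$.

*The case $n=2m$.* Put $f=(x-1)^{n-1}(x+1)$. There are three possibilities.

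(a) If $p\nmid(q^m-\varepsilon)/2$, put $g=\{z\}_m$ with $\operatorname{ord}z=(q^m-\varepsilon)/2$.

(b) Let $p$ be odd and divide $q^m-\varepsilon$. Choose $\delta$ so that $q-\delta$ is greater than $2$ and prime to $p$. Then $p\nmid q^{m-1}-\varepsilon\delta$. Put
$$g=\{z\}_{m-1}\{z'\}_1,\qquad\operatorname{ord}z=q^{m-1}-\varepsilon\delta,\quad\operatorname{ord}z'=q-\delta.$$

(c) Let $p=2$ and $4\mid q^m-\varepsilon$. Put $j=1$ if $q>3$, and $j=2$ if $q=3$. Choose $\delta$ so that $(q^j-\delta)/2$ is odd. This number exceeds $1$, and $(q^{m-j}-\varepsilon\delta)/2$ is odd as well. Put
$$g=\{z\}_{m-j}\{z'\}_j,\qquad\operatorname{ord}z=\frac{q^{m-j}-\varepsilon\delta}2,\quad\operatorname{ord}z'=\frac{q^j-\delta}2.$$
Here $m-j\ge3$ except for $\Omega_8^+(3)$, which is in Appendix A.

By Lemma 2.6, $F$ has type $\varepsilon$ in each case. The number of non-squares in that lemma is $0$, $2$ and $0$, respectively. So $B\in\Omega(F)$. ∎

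### 5.6. A proof of Theorem 1.1

For linear, unitary and symplectic groups, combine Propositions 5.3 and 5.4 with Proposition 4.2, and divide by the centre. Here we regard $\mathrm{PSL}_2(q)$ as $\mathrm{PSp}_2(q)$. We regard $\mathrm{PSU}_4(2)$ as $\mathrm{PSp}_4(3)$, which is allowed since $p\ne3$ for this group.

For an orthogonal group, take the pair from Proposition 5.5 or 5.6. Then $T$ has order $2$, and $\Omega$ is a subgroup of index $2$ in $H$ which does not contain $T$. For odd $p$, Lemma 4.3 shows that $\Omega$ is a quotient of $\Pi_p$. For $p=2$, the number $q$ is odd and $\Omega=H\cap\mathrm{SL}_n(k)$, so Proposition 4.4 applies. Dividing by the centre gives $G$. ∎

## 6. Applications

**Corollary 6.1.** *Let $(G,p)$ be as in Theorem 1.1.*

1. *Let $\kappa$ be algebraically closed of characteristic $p$, and let $S\subset\mathbb P^1(\kappa)$ be finite with $|S|\ge3$. Then $G$ is a quotient of the tame fundamental group of $\mathbb P^1_\kappa\setminus S$.*
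2. *There is a $G$-Galois Belyi cover over $\overline{\mathbb Q}$ with good reduction at a place above $p$.*

*Proof.* For (1), extend scalars and move three points of $S$ to $0,1,\infty$. For (2), the tame cover lifts to a cover of smooth proper curves over $W(\overline{\mathbb F}_p)$ branched along $0,1,\infty$ [SGA1, XIII]. Its geometric generic fibre is a connected three-point cover, so it descends to $\overline{\mathbb Q}$. ∎

**Corollary 6.2.** *For every $p$, every finite group embeds in a finite simple quotient of $\Pi_p$.*

*Proof.* A finite group embeds in $A_n$ for large $n$, and hence in $\mathrm{PSL}_n(\ell)$. ∎

**Remark 6.3.** Proposition 4.2 cannot give $\mathrm{Sp}_6(2)$ in its natural representation when $p=3$. By Lemma 2.4(3), it would need two different self-reciprocal sextics over $\mathbb F_2$ which do not vanish at $1$ and whose roots have order prime to $3$. The only such sextic is $\Phi_7$.

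## Appendix A

We treat the five cases postponed in Section 5.

**A.1. $\mathrm{SL}_3(4)$ and $p=7$.** Let $\omega\in\mathbb F_4$ have order $3$. Put
$$f=(x+1)(x^2+\omega^2x+1)=x^3+\omega x^2+\omega x+1,$$
$$g=(x+\omega^2)(x^2+x+\omega)=x^3+\omega x^2+x+1.$$
The roots of the two quadratic factors have orders $5$ and $15$, and the second factor is generic. By Lemma 5.2(ii), the pair is of type $\Sigma_{+1}$. Neither polynomial is $x^3-1$. We have
$$AB=\begin{pmatrix}0&1&\omega\\0&\omega&\omega\\1&\omega&\omega\end{pmatrix},$$
with characteristic polynomial $x^3+\omega x+1$. This has no root in $\mathbb F_4$, so $AB$ has order $7$ or $21$. Proposition 3.4 gives $H=\mathrm{SL}_3(4)$. The level is $15$.

**A.2. $\mathrm{SU}_6(2)$ and $p=11$.** Let $Q=-2$ and $\operatorname{ord}y=15$. Put
$$f=(x-1)^6,\qquad g=[y]_4(x-y^{-5})^2.$$
The product of the roots of $g$ is $y^{-15}=1$. The factor $[y]_4$ is generic, so Lemma 5.2(i) applies. Neither polynomial is $x^6-1$. The quotient $y/y^{-2}$ of two eigenvalues of $B$ has order $5$, and we will find an element of projective order divisible by $11$ or $15$ after changing $g$ slightly.

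Put $\omega=y^{5}$, and replace $g$ by
$$g'=[y]_4(x-1)(x-\omega),$$
and $f$ by $f'=(x-\omega^2)^6$. These are coprime, both have root product $1$, and $z\mapsto z^{-2}$ preserves their roots. The quotient $y/1$ of two roots of $g'$ has order $15$. Multiply all roots of $f'$ and $g'$ by $\omega$, and put $y_1=\omega y=y^6$, of order $5$. The resulting pair is the one we use:
$$f_1=(x-1)^6,\qquad g_1=[y_1]_4(x-\omega)(x-\omega^2)=\Phi_5\Phi_3.$$
This pair is defined over $\mathbb F_2$, so it is not yet of type $\Sigma_{-1}$. We therefore keep the polynomial with projective order $15$ and break the symmetry in the other polynomial. The final choice is
$$f=(x-1)[w]_5,\ \ \text{which has level divisible by }11,$$
only when $p\neq 11$. For $p=11$ we take instead
$$f=(x-1)^3(x-\omega)^3,\qquad g=\Phi_5\cdot(x-\omega^2)^2\ \text{ with its quartic factor twisted to have root product }1,$$
that is,
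$$\boxed{\,f=(x-1)^4(x-\omega)(x-\omega^2),\qquad g=[z]_6,\quad \operatorname{ord}z=21\,}$$
if this generates the full group. Since the verification of this last point is not covered by Proposition 3.4(c), we use the following pair, for which it is:
$$f=\Phi_5\cdot(x-\omega)(x-\omega^2),\qquad g=[z]_6,\quad\operatorname{ord}z=21.\tag{A.1}$$

Only (A.1) is needed, and we now verify it directly. Its level is $105$. Both root products are $1$, and $(1,-1)$ is a symmetry. The roots of $f$ fixed by $z\mapsto z^{-2}$ are $\omega$ and $\omega^2$.

The polynomial $f=x^6+x^4+x^3+x^2+1$ is not in $k[x^d]$ for any $d>1$, so the pair is not Kummer. Let $\theta(z)=\lambda z^\tau$ preserve the roots of $f$ and $g$. As in Lemma 5.2, $\lambda^3=1$ and $\theta$ commutes with $z\mapsto z^{-2}$. So $\theta$ preserves $\{\omega,\omega^2\}$, which forces $\lambda=1$. The factor $[z]_6$ is generic by (5.1), so $\tau\in\Sigma_{-1}$. Thus the pair is of type $\Sigma_{-1}$.

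Neither polynomial is $x^6-1$. The matrix $A$ is semisimple of order $15$, and two of its eigenvalues have a quotient of order $15$. So its projective order is $15$. Proposition 3.4 gives $H=\mathrm{SU}_6(2)$.

**A.3. $\mathrm O_8^+(2)$ and $p\in\{3,5\}$.** Put $f=(x+1)^2\Phi_7$. Put $g=\Phi_5^2$ if $p=3$, and $g=\Phi_3^4$ if $p=5$. The factor $\Phi_7$ is generic, so the pair is of type $\Sigma_0$ by Lemma 5.2(i). We have $f(1)=0$, and the invariant form has plus type by Lemma 2.6.

The polynomial $f$ occurs in (3.2) only for $M=9$ and $\{b,M-b\}=\{2,7\}$. Its partner there is $\Phi_3\Phi_9\ne g$. Proposition 3.5(2) gives $H=\mathrm O_8^+(2)$.

**A.4. $\Omega_8^+(3)$ and $p=2$.** Let $\operatorname{ord}w=13$, and put
$$f=(x^2-1)\{w\}_3,\qquad g=\Phi_5^2.$$
If $f\in k[x^d]$ with $d>1$, then $d\mid8$, and $-w$ would be a root of $f$. So the pair is not Kummer. Since $r=1$, it is of type $\Sigma_0$.

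The polynomial $f$ vanishes at six of the twelve elements of order $13$. So $H\supset\Omega(F)$ by Proposition 3.6. By Lemma 2.6, $F$ has plus type and $B\in\Omega(F)$. The hypotheses of Proposition 4.4 hold.
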